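\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mM}{\mathcal M}
\newcommand{\mV}{\mathcal V}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}

\title{Scalar curvature and the Euler class of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a Gauss--Bonnet inequality for scalar curvature in all dimensions: every metric on a closed oriented aspherical $n$-manifold $M$ satisfies $|\langle e(TM),[M]\rangle|\le C_n\int_M(R^-)^{n/2}$, where $R^-$ is the negative part of the scalar curvature. The same integral bounds all $L^2$-Betti numbers and the integral foliated simplicial volume of $M$.
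\end{abstract}

\section{Introduction}

By the Gauss--Bonnet theorem, a closed oriented aspherical surface satisfies $4\pi|\chi|\le\int R^-$, where $R$ is the scalar curvature and $R^-=\max(-R,0)$. In higher dimensions the Chern integrand involves the whole curvature tensor, and what is known about scalar curvature and Euler classes consists mostly of vanishing theorems. Yu and Zhang \cite{YZ} showed that $\langle\widehat A(TM)e(F),[M]\rangle=0$ for flat bundles $F$ over spin manifolds of positive scalar curvature. This is now part of the vanishing of all higher $\widehat A$-genera \cite{MWXYZ}.

In this paper we extend the two-dimensional inequality to every dimension. Let $M$ be a closed connected oriented manifold of dimension $n\ge3$ with fundamental group $\Gamma$. The constants $C_n$ depend only on $n$.

\begin{thm}\label{t1}
If $M$ is aspherical, then every Riemannian metric $g$ on $M$ satisfies
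\[
|\langle e(TM),[M]\rangle|\le\sum_k b_k^{(2)}(M)\le C_n\int_M(R_g^-)^{n/2}\,dv_g .
\]
\end{thm}

\begin{rem}
Asphericity cannot be dropped: for even $n$, connected sums of copies of $S^2\times S^{n-2}$ have positive scalar curvature and unbounded Euler characteristic. Finite covers of an even-dimensional hyperbolic manifold show that the linear dependence on the integral is optimal.
\end{rem}

By Atiyah's $L^2$-index theorem, the signature obeys the same bound. Thus an aspherical manifold with nonzero Euler characteristic or signature has Yamabe invariant at most $-c_n<0$, and one with Yamabe invariant zero is $L^2$-acyclic.

Theorem \ref{t1} follows from a statement about integral cycles. Let $\Gamma$ act freely and continuously on a Cantor set $\Omega$, preserving a Borel probability measure. Such actions always exist \cite{HM}. The \emph{integral foliated simplicial volume} $|M|^\Omega$ is the infimum of $\sum_j\int_\Omega|a_j|$ over the cycles
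\[
\sum_j a_j\otimes\sigma_j\in L^\infty(\Omega;\Z)\otimes_{\Z\Gamma}C_n(\widetilde M;\Z)
\]
that are homologous to an integral fundamental cycle of $M$.

\begin{thm}\label{t2}
If $M$ is aspherical, then $|M|^\Omega\le C_n\int_M(R_g^-)^{n/2}dv_g$ for every metric $g$. The bound remains true if the $a_j$ are required to be locally constant.
\end{thm}

Schmidt \cite{Sch} proved that $\sum_kb_k^{(2)}(M)\le2^{n+1}|M|^\Omega$, so Theorem \ref{t2} implies Theorem \ref{t1}. It also controls the topology of finite covers.

\begin{cor}\label{t3}
Let $M$ be aspherical. Let $\Gamma_1\supset\Gamma_2\supset\cdots$ be normal subgroups of finite index with trivial intersection, and put $M_i=\widetilde M/\Gamma_i$. Let $\beta(M_i)$ be the integral simplicial volume, the rank of the fundamental group, a Betti number over any field, or $\log|\mathrm{tors}\,H_k(M_i;\Z)|$. Then
\[
\limsup_{i\to\infty}\frac{\beta(M_i)}{[\Gamma:\Gamma_i]}\le C_n\int_M(R_g^-)^{n/2}\,dv_g .
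\]
\end{cor}

Indeed, for $\Omega=\varprojlim\Gamma/\Gamma_i$ a cycle with locally constant coefficients is a cycle in $M_i$ for all large $i$. The last three invariants are at most $C_n$ times the first \cite{FLPS,Lo,Sa2}.

Theorem \ref{t1} is predicted by two conjectures of Gromov taken together; see \cite[\S1]{BS}. One bounds the real simplicial volume $\|M\|$ by $\int(R^-)^{n/2}$, and was proved recently by OpenAI \cite{OA2}. The other bounds the $L^2$-Betti numbers of an aspherical manifold by $C_n\|M\|$ and is, to our knowledge, open. Since $\|M\|\le|M|^\Omega$, Theorem \ref{t2} strengthens \cite{OA2} for aspherical manifolds. Volume bounds for $L^2$-Betti numbers were proved by Sauer \cite{Sa1}, following Gromov, under a lower Ricci bound. Braun and Sauer \cite{BS} proved them, also for $|M|^\Omega$, under an upper bound on the volumes of unit balls in $\widetilde M$. A lower scalar curvature bound gives neither hypothesis, and does not even control the volume entropy \cite{KSX}.

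The main difficulty is integrality. A real cycle of small norm can be obtained by duality, but it may be spread over arbitrarily many simplices, and then it gives no bound on Betti numbers. An integral cycle has to come from an actual piece of the manifold. However, the deformations that preserve scalar curvature bounds control only a weighted volume, and regions of small weight may be enormous.

Our proof is inspired by \cite{OA1,OA2}, whose graph deformations go back to Schoen and Yau \cite{SY2}. We use none of their theorems, but several ideas are theirs. These are the measured families, the sweeps through the coordinates of a probability map, the equation (\ref{eq0}) below, the growth rate $E^{n/2}$, and the comparison with a resolved dual cycle by a degree estimate. Sections \ref{s3.2}, \ref{s3.3} and \ref{s6} prove variants of their results in the form we need. Three further steps produce the integral cycle. We let the energy coefficient $E$ tend to infinity while the target stays fixed. We pass to an extremal sequence, on which the weight becomes constant in measure. Finally we join the region of small weight to the rest by a neck, and show that this region carries no homology.

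The paper is arranged as follows. Section \ref{s2} collects formulas for weighted scalar curvature. Section \ref{s3} enlarges the metric, and Section \ref{s4} studies extremal sequences. Section \ref{s5} builds the cycle and reduces Theorem \ref{t2} to a degree estimate, which is proved in Section \ref{s6}.

\section{Weighted scalar curvature and graphs}\label{s2}

This section prepares the tools. Section \ref{s2.1} introduces the space on which we work, Section \ref{s2.2} gives two deformation formulas, and Section \ref{s2.3} solves the equations used later.

\subsection{The lamination}\label{s2.1}

Fix a metric $g_0$ on $M$ and a point $o\in\widetilde M$. We identify $\gamma\in\Gamma$ with $\gamma o$ and call it a \emph{label}. Distances in $\widetilde M$ refer to $g_0$.

The space $\mM=(\widetilde M\times\Omega)/\Gamma$ is compact, and its leaves are copies of $\widetilde M$. Metrics and derivatives on $\mM$ are leafwise, and \emph{smooth} means that all leafwise derivatives are continuous on $\mM$. We integrate over the product of $\Omega$ with a fundamental domain in $\widetilde M$. The divergence theorem holds because the measure on $\Omega$ is invariant, and the maximum principle holds because $\mM$ is compact.

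Given $r>0$, freeness and compactness give a finite clopen partition of $\Omega$ that separates $\omega$ from $\gamma\omega$ whenever $0<d(o,\gamma)\le r$. By greedy recoloring we may assume that it has
\begin{equation}\label{col}
q\le\#\{\gamma:d(o,\gamma)\le r\}\le e^{C(M,g_0)(r+1)}
\end{equation}
parts, called colors. On the leaf $\omega$ we give the label $\gamma$ the color of $\gamma^{-1}\omega$. Distinct labels of one color are then more than $r$ apart, and we call the coloring \emph{$r$-separated}.

A \emph{root map of radius $\rho$} is an equivariant family of smooth functions $F_\gamma\ge0$ on $\widetilde M\times\Omega$ with $\sum F_\gamma^2=1$ and with $F_\gamma$ supported in $B(\gamma,\rho)$. For a $2\rho$-separated coloring, let $F_i$ be the sum of the $F_\gamma$ of color $i$. This gives a map $\bar F=(F_i):\mM\to\R^q$ with $|d\bar F|=|dF|$. Norms of differentials are Hilbert--Schmidt norms.

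\subsection{Two deformation formulas}\label{s2.2}

For a smooth function $f$, let $R_f=R+2\Delta f-|\nabla f|^2$ be Perelman's weighted scalar curvature \cite{P}, and let $\dv_f$ be the divergence for the measure $e^{-f}dv$. Integration by parts gives
\begin{equation}\label{ibp}
\int\bigl(4|\nabla v|^2+Rv^2\bigr)dv=\int\bigl(4|\nabla\zeta|^2+R_f\zeta^2\bigr)e^{-f}dv,\qquad v=\zeta e^{-f/2}.
\end{equation}
In dimension $m$, the usual conformal formulas give
\begin{equation}\label{conf}
e^{2\varphi}R_{f+(m-1)\varphi}(e^{2\varphi}g)=R_f(g)-2\langle\nabla\varphi,\nabla f\rangle-(m-1)|\nabla\varphi|^2 .
\end{equation}

Let $W(t)$ be a function such that $(W^2-1)/t^2$ is a positive smooth function of $t^2$ and $0<tW_t\le2W$ for $t>0$. For a smooth function $u$, put
\[
t=|\nabla u|,\quad \nu=\nabla u/t,\quad \xi=(1-W^{-2})^{1/2},\quad X=\xi\nu,\quad h=\dv_fX,
\]
\[
g'=g+(W^2-1)\,\nu^\flat\otimes\nu^\flat,\qquad f'=f+\log W .
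\]
The objects $X,g',f'$ are smooth, $e^{-f'}dv_{g'}=e^{-f}dv_g$, and $g'^{-1}=g^{-1}-X\otimes X$. A dot denotes the derivative along $\nu$. We write $S$ for a level set of $u$ and $\II$ for its second fundamental form.

\begin{lem}\label{l1}
Put $\kappa=tW_t/W$ and $T=\kappa(2-\kappa)|\nabla^S\log t|^2\ge0$. Where $t>0$,
\[
R_{f'}(g')=R_f(g)+h^2+2\xi\dot h+\dot\xi^2+\xi^2|\II|^2+(\partial_\nu W^{-1})^2+T .
\]
\end{lem}

\begin{proof}
Write $g=N^2du^2+g_S$ with $N=1/t$, and put $H=\dv_f\nu$. The Gauss and Riccati equations give
\begin{equation}\label{fol}
R_f(g)=R_{f-\log N}(g_S)-|\nabla^S\log N|^2-|\II|^2-H^2-2\dot H .
\end{equation}
For a function $a$, set
\[
\mathcal J(a)=(\dv_fa\nu)^2+2a\,\partial_\nu\dv_f(a\nu)=\partial_\nu^2(a^2)+2H\partial_\nu(a^2)+a^2(H^2+2\dot H)-\dot a^2 .
\]
The deformation fixes the first term on the right of (\ref{fol}). It replaces $N$ by $WN$, $\II$ by $\II/W$, and $H^2+2\dot H=\mathcal J(1)$ by $\mathcal J(W^{-1})$. Since $\xi^2+W^{-2}=1$, we have $\mathcal J(1)-\mathcal J(W^{-1})=\mathcal J(\xi)+\dot\xi^2+(\partial_\nu W^{-1})^2$. Finally $\nabla^S\log(WN)=(\kappa-1)\nabla^S\log t$.
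\end{proof}

In the interior of $\{t=0\}$ the formula holds with all added terms equal to zero. Inequalities between continuous quantities derived from it therefore hold everywhere.

Unless stated otherwise, $W=\sqrt{1+t^2}$. Then $g'=g+du^2$ is the graph metric, $\kappa=\xi^2$, and
\begin{equation}\label{gr}
|d\log W|_{g'}^2\le(\partial_\nu W^{-1})^2+T,\qquad |d\log W|_g^2\le4\xi^2(\dot\xi^2+T)\quad\text{if }\xi^2\le\tfrac12 .
\end{equation}

\subsection{Prescribed graphs and optimal weights}\label{s2.3}

\begin{lem}\label{l2}
Let $a_-<a_+$ be smooth functions on $\mM$, where $a_+=\infty$ is allowed. Let $h(x,u,\xi^2)$ be smooth for $a_-<u<a_+$ and $\xi^2\in[0,1]$. Assume that $\partial_uh>0$ and that $h\to\pm\infty$ uniformly as $u\to a_\pm$. Then $\dv_fX=h(x,u,\xi^2)$ has a smooth solution with $a_-<u<a_+$.
\end{lem}

\begin{proof}
At a maximum of $u-\psi$ we have $\dv_fX(u)\le\dv_fX(\psi)$. This \emph{comparison principle} keeps $u$ uniformly inside its range. At a maximum of $t$, differentiating the equation along $\nu$ bounds $t\,\partial_uh$, and hence $t$. The equation is then uniformly elliptic, and interior estimates bound all derivatives.

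Now use the continuity method, starting from any function in the range and subtracting a multiple of its defect. The linearization has a strictly negative coefficient of order zero, so it is invertible on bounded functions on each leaf. By uniqueness, its inverse preserves continuity in $\omega$.
\end{proof}

A \emph{configuration} is a triple $(g,\phi,E)$, where $g$ is a metric on $\mM$, $\phi$ is a root map or a smooth map to $\R^q$, and $E>0$. Put
\[
P_f=R_f-E|d\phi|^2+n/2 .
\]
The equation $P_f=f$ has a unique smooth solution. This follows by the same continuity method, since the maximum principle bounds $f$ and the equation for $e^{-f/2}$ is semilinear. We call $f$ the \emph{optimal weight}, and set
\[
\mu=E^{-n/2}e^{-f}dv,\qquad\mV(g,\phi,E)=\mu(\mM).
\]
Up to normalization, $-\log\mV$ is an expander entropy in the sense of \cite{FIN}.

\begin{lem}\label{l3}
Suppose that $P_{f_1}\ge\varrho+G$, where $f_1$ is smooth and $\varrho,G$ are bounded. Put $\mathfrak m=E^{-n/2}e^{-\varrho}dv$, $r=d\mu/d\mathfrak m$ and $\zeta=e^{(f_1-f)/2}$. Then
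\[
\mV+\int G\,d\mu+\int(r\log r-r+1)\,d\mathfrak m+4E^{-n/2}\int|\nabla\zeta|^2e^{-f_1}dv\le\mathfrak m(\mM).
\]
\end{lem}

\begin{proof}
Apply (\ref{ibp}) to $v=e^{-f/2}$, once with $f$ and once with $f_1$. This gives $\int(f-\varrho)d\mu\ge\int G\,d\mu+4E^{-n/2}\int|\nabla\zeta|^2e^{-f_1}dv$. The left side equals $-\int r\log r\,d\mathfrak m$.
\end{proof}

In particular, if $G=0$, $\mathfrak m(\mM)$ stays bounded and $\mathfrak m(\mM)-\mV\to0$, then $\mu-\mathfrak m\to0$ in total variation.

\section{Enlarging the metric}\label{s3}

The goal of this section is the following result.

\begin{prop}\label{p1}
Suppose that $R_{g_0}\ge-1$. Then there are a root map $F$ of some radius $\rho$, a $10\rho$-separated coloring with $q$ colors, and configurations $(g_j,\phi_j,E_j)$ with $\phi_j:\mM\to\R^q$, such that $\mV(g_j,\phi_j,E_j)\le C_n\Vol(M,g_0)$ and
\begin{equation}\label{adm}
E_j\to\infty,\qquad E_j^{1/4}\sup|d\phi_j|\to0,\qquad\limsup_j\,\sup|\phi_j-\bar F|\le1/20 .
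\end{equation}
\end{prop}

Section \ref{s3.1} describes the basic operation. Sections \ref{s3.2} and \ref{s3.3} increase $E$ while the radius of the root map grows. Section \ref{s3.4} continues with a fixed target.

\subsection{Sweeps}\label{s3.1}

A \emph{sweep} starts from $(g,f)$ and adds graphs of functions $u_1,\dots,u_q$ one after another. Each $u_i$ solves an equation $\dv X_i=h_i$ for the metric and weight $f_{i-1}$ produced by the previous steps. The result is $g'=g+\sum du_i^2$ and $f'=f+\Lambda/2$, where
\[
\Lambda=2\sum\log W_i=\log\det(g^{-1}g').
\]
Put $U=\sum u_i^2$, $s=\sum\xi_i^2$ and $y=\sum|du_i|_{g'}^2$. Since $g'^{-1}=g^{-1}-\sum X_i\otimes X_i$, we have $y=n-\mathrm{tr}_{g'}g=\sum|X_i|_g^2$. Also $\xi_it_i=W_i-W_i^{-1}$ and $|X_i|_g\le\xi_i$. It follows that
\begin{equation}\label{alg}
y\le s\le\Lambda\le\sum\xi_it_i,\qquad y\le n(1-e^{-\Lambda/n}),\qquad\Lambda\ge y+\frac{y^2}{2n}.
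\end{equation}
These relations do not involve $q$.

The next two subsections sweep a root map $F$ of radius $\rho$, and they share the following localization. Let $\theta\ge1$, $\ell=\sup|dF|$ and $g\ge c_0^2g_0$. For a suitable $\rho'=\rho+C(c_0)$, take a $3\rho'$-separated coloring. Choose smooth functions $\theta_i\ge\theta$ that equal $\theta$ on the $\rho$-balls about the labels of color $i$, equal a constant $K_i$ outside the $(\rho'-2)$-balls, and satisfy $|\nabla\theta_i|\le\frac12\theta_i\sqrt{\theta_i-\theta}$. Truncations of $\theta\sec^2(\sqrt\theta\,d/4)$, where $d$ is a smoothed distance function, allow $K_i$ to be arbitrarily large. Then
\begin{equation}\label{abs}
2\xi u|\nabla\theta_i|\le(\theta_i-\theta)\xi^2+\tfrac14\theta_i^2u^2 .
\end{equation}
Put $\tilde F_i=(F_i^2+\delta_i^2)^{1/2}$ with $0<\delta_i\le1$.

Our equations will have the form $h_i=\theta_iu_i-Q_i$ with $u_i>0$. The maximum principle will bound $u_i$ from above, and $Q_i$ will be bounded where $u_i$ is bounded below, in both cases independently of $K_i$ and $\delta_i$. So by the comparison principle, a large $K_i$ makes $u_i$ as small as we please outside the $(\rho'-1)$-balls. We choose $\delta_i$ after $K_i$, and write $o(1)$ for errors that tend uniformly to zero with the $\delta_i$.

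Given $\eta\in(0,1]$, put $\eta_1^2=\eta/(1+\ell^2)$. Let $\chi_\gamma$ be equivariant cutoffs, equal to $1$ on $B(\gamma,\rho'-1)$ and supported in $B(\gamma,\rho')$. Let $F'$ be the normalization of $(\chi_\gamma^2u_i^2+\eta_1^2F_\gamma^2)^{1/2}$, where $i$ is the color of $\gamma$. If the $u_i$ are small enough outside the $(\rho'-1)$-balls, then $F'$ is a root map of radius $\rho'$ with
\begin{equation}\label{norm}
|dF'|_{g'}^2\le\frac{y+\eta}{\max(U,\eta_1^2)}.
\end{equation}

\subsection{Bounded coefficients}\label{s3.2}

\begin{lem}\label{l4}
Suppose that $R_{g_0}\ge-1$. For every $E_*>0$ there are a metric $g$ on $\mM$ and a root map $F$ with $R_g\ge E_*|dF|^2-C(n,E_*)$ and $\Vol(g)\le\Vol(g_0)$.
\end{lem}

\begin{proof}
Assume that $R_g\ge E|dF|^2-\theta$ with $E\le E_*$ and $\theta\ge1$. This holds for $g_0$ and any $F$, with $\theta=2$ and $E$ small. Starting from $f=0$, sweep with
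\begin{equation}\label{eq0}
h_i=\theta_iu_i-Q_i,\qquad Q_i=\frac{E\tilde F_i^2+\xi_i^2}{2u_i}.
\end{equation}
Drop the index from $u,\xi,W,Q$. Using $t=\xi W$, $|X|_g\le\xi$ and (\ref{abs}), we get
\begin{align*}
\dot\xi^2-2\xi\dot Q+E|dF_i|_g^2&\ge(\dot\xi-\xi^2/u)^2+(W-1)\xi^4/u^2,\\
h^2+2\xi\,\partial_\nu(\theta_iu)&\ge Q^2+\tfrac34\theta_i^2u^2+\theta\xi t-\theta EF_i^2-o(1).
\end{align*}
Let $D_i=\frac34\theta_i^2u^2+(\dot\xi-\xi^2/u)^2+(W-1)\xi^4/u^2+\xi^2|\II|^2+T$ and $\Xi=\sum(Q_i^2+D_i)$. Lemma \ref{l1} and (\ref{alg}) give
\[
R_{f'}(g')\ge\Xi+\theta(\Lambda-1-2E).
\]
Since $\sum u_iQ_i\ge(E+s)/2$, we have $\sum Q_i^2\ge(E+s)^2/4U\ge Es/U$. We claim that
\begin{equation}\label{gain}
\Xi\ge(1+c)Ey/U,\qquad c=c(n,E_*)>0 .
\end{equation}

Suppose first that $s\le s_0$ at the point considered, where $s_0(n)$ is small. We have $\xi\,\mathrm{tr}\,\II=h-\dot\xi+\xi\dot f_{i-1}$, and therefore
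\[
Q\le Q+\xi^2/u\le\theta_iu+|\dot\xi-\xi^2/u|+\sqrt n\,\xi|\II|+\xi|\nabla f_{i-1}| .
\]
By (\ref{gr}), the bound $\xi^2/u\le2Q$ and Cauchy--Schwarz, $|\nabla f_{i-1}|^2\le Cs\,\Xi$. Hence $\sum Q_i^2\le C\sum D_i+Cs^2\Xi$. For small $s_0$ this gives $\sum D_i\ge c\sum Q_i^2$, which implies (\ref{gain}).

Now let $s\ge s_0$, and fix a small $c_1=c_1(n)>0$. If all $\xi_i^2\le c_1$, then $\Lambda\le(1+2c_1)s$, and (\ref{alg}) gives $y\le s/(1+c)$. Otherwise some $D_i$ is at least $c/U$, which suffices because $Ey\le nE_*$. This proves (\ref{gain}).

Put $E'=(1+c/3)E$. As $\Xi\ge E^2/4U$, (\ref{norm}) and (\ref{gain}) give $\Xi\ge E'|dF'|^2_{g'}$ for small $\eta$. Let $x=\Lambda/(n-1)$ and $g''=e^{-x}g'$. Then $dv_{g''}\le dv_g$, and (\ref{conf}) gives
\[
R_{g''}\ge E'|dF'|_{g''}^2+\theta e^x(x-1-2E)\ge E'|dF'|_{g''}^2-\theta e^{2E}.
\]
Iterate until $E\ge E_*$. The coefficients grow geometrically, so their sum, and hence the final $\theta$, is bounded in terms of $n$ and $E_*$.
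\end{proof}

\subsection{Large coefficients}\label{s3.3}

For $0<c\le\frac12$, put
\[
E'=(1+c)E,\qquad\theta=\frac1{2c},\qquad\epsilon=2cE,\qquad a=2\theta-\frac12 .
\]
Then $\theta\epsilon=E$ and $E'/\epsilon=\theta+\frac12$. By (\ref{alg}),
\begin{equation}\label{flat}
\theta(2\Lambda-y)-\frac{E'}\epsilon y-\frac\Lambda2\ge\frac{a}{2n}y^2-y=\frac{(ay-n)^2}{2na}-\frac n2\log(1+c)+O(c^2).
\end{equation}

\begin{lem}\label{l5}
There is $E_*=E_*(n)$ with the following property. If $E\ge E_*$ and $F$ is a root map, then there are $g'\ge g$ and a root map $F'$ of radius $\rho'$ such that
\[
\mV(g',F',E')\le e^{C(c^2+c/E)}\mV(g,F,E),\qquad1+\sup|dF'|^2\le Cc^{-3}(1+\ell^2).
\]
\end{lem}

\begin{proof}
Let $\psi$ be a bounded smooth function on $[0,\infty)$ with $|\psi'|\le1$ and $\psi(m)=1-m$ for $m\le2$. Put $b(m)=\frac12(\psi^2+1-m^2)$. Then $b=1-m$ for $m\le2$, and
\[
b'\le-1,\qquad2(b-mb')\ge1+b'^2,\qquad|b|\ge|1-m|,\qquad b\le C-m^2/2 .
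\]
Starting from the optimal weight, sweep with
\[
h_i=\theta u_i\,b(v_i/u_i)+(\theta_i-\theta)u_i,\qquad v_i=\sqrt\epsilon\,\tilde F_i .
\]
Write $m=v_i/u_i$. Completing the square in $dv_i$, we find
\[
2\xi\,\partial_\nu(\theta ub)+E|dF_i|_g^2\ge\theta\bigl(2(b-mb')\xi t-b'^2|X|_g^2\bigr)\ge\theta(2\xi t-|X|_g^2).
\]
The maximum principle gives $u_i\ge\sqrt\epsilon\,\delta_i/(C\sqrt{K_i})$. So outside the support of $F_i$ we have $ub=u+o(1)$ and $h=\theta_iu+o(1)$, and (\ref{abs}) controls the terms containing $\theta_i$. Summing,
\[
R_{f'}(g')-R_f(g)+E|dF|_g^2\ge\theta(2\Lambda-y)+\tfrac12\theta^2\sum u_i^2b(v_i/u_i)^2-o(1).
\]
The last sum is at least $(\sqrt\epsilon-\sqrt U)_+^2$, and also at least $(\epsilon/2-CU)_+^2/U$. With $z=(\epsilon/U-1)_+$, it is therefore at least $C^{-1}\epsilon z^2/(1+z)$.

Take $\eta=c^3$ in (\ref{norm}). Then $E'|dF'|^2\le(E'/\epsilon)(y+c^3)(1+z)$. Since $y\le n$, for $E\ge E_*$ we have
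\[
2\theta z(y+c^3)\le\frac{\theta E}{2C}\,\frac{z^2}{1+z}+\frac{C'\theta}{E}(y+c^3)^2,
\]
where $C'$ depends only on $n$. The last term lowers the coefficient of $y^2$ in (\ref{flat}) by a factor $1-O(1/E)$. Hence the new configuration satisfies
\[
P_{f'}\ge f'-\tfrac n2\log(1+c)-C(c^2+c/E).
\]
Lemma \ref{l3} gives the first assertion, and (\ref{norm}) gives the second.
\end{proof}

\subsection{Sweeps with a fixed target}\label{s3.4}

Once $E$ exceeds a power of $\log q$, the map can be confined pointwise in the Euclidean norm of $\R^q$.

\begin{lem}\label{l6}
Let $\phi:\mM\to\R^q$. Assume that $E$ is large in terms of $n$, that $c\ge E^{-1/100}$, and that $q$ and $\ell=\sup|d\phi|$ are at most $\exp(E^{1/100})$. Then there are $g'\ge g$ and $\phi'$ with $|\phi'-\phi|\le E^{-1/5}$, $|d\phi'|_{g'}^2\le n/\epsilon$ and
\[
\mV(g',\phi',E')+\frac c{2n}\int(E'|d\phi'|^2-n)_+^2\,d\mu'\le e^{Cc^2}\mV(g,\phi,E).
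\]
Here $\mu'$ is the measure of the new configuration.
\end{lem}

\begin{proof}
Put $\Sigma=E^{1/2}$, $L=E^{1/20}$, $k=L/\Sigma$ and $T_i=(2+i/q)\Sigma$. Choose a smooth nondecreasing function $B$ with $B=1$ on $[0,\Sigma]$, $B'\le kB$ and $B(2\Sigma)\ge e^{L/2}$. Let $B_i\ge B$ be a nondecreasing function that agrees with $B$ up to $T_i-\Sigma/2q$, satisfies $B_i'\le e^{-L/4}B_i^2$ beyond that point, and blows up at $T_i$. Such a function exists because $e^{-L/4}\ll1/q$.

Put $v=\sqrt\epsilon\,\phi$ and $S_i=\sum_{j\le i}(u_j-v_j)^2$. Starting from the optimal weight, sweep with
\[
h_i=\theta(u_i-v_i)B_i(S_i).
\]
By induction, Lemma \ref{l2} gives solutions with $S_i<T_i$. So $\phi'=u/\sqrt\epsilon$ satisfies the two pointwise bounds. We claim that
\begin{equation}\label{cl}
R_{f'}(g')-R_f(g)+E|d\phi|_g^2\ge\frac{E'}\epsilon y+\frac\Lambda2+\frac a{2n}y^2-y .
\end{equation}
As $E'|d\phi'|^2=(\theta+\frac12)y\le ay$, the lemma then follows from (\ref{flat}) and Lemma \ref{l3}.

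Where $S_q\le\Sigma$, we have $2\xi\dot h_i+\theta|dv_i|_g^2\ge\theta(2\xi t-|X_i|_g^2)$, and (\ref{cl}) follows from (\ref{flat}).

Suppose that $S_q>\Sigma$, and put $B_*=B(S_q)$. Then
\[
\sum h_i^2\ge\theta^2\int_0^{S_q}B^2\ge\frac{\theta^2B_*^2}{8k},\qquad|dS_{i-1}(X_i)|\le4\sqrt\Sigma\,\bigl(\xi_i+|dv|_g|X_i|_g\bigr).
\]
If $S_i\le T_i-\Sigma/2q$, then
\[
2\xi\dot h_i\ge2\theta\xi t-14\theta LB_*|dv_i|_g|X_i|_g-2k|h_i|\,|dS_{i-1}(X_i)| .
\]
Since $\sum|X_i|_g^2\le n$, the middle terms add up to at most $\frac14\sum h_i^2+CkL^2|dv|_g^2$. The last term is at most $\frac14h_i^2+CkL(\xi_i^2+|dv|_g^2|X_i|_g^2)$.

If $S_i>T_i-\Sigma/2q$, then $(u_i-v_i)^2\ge\Sigma/2q$ and $B_i\ge e^{L/2}$. In this case
\[
2\xi\dot h_i\ge2\theta\xi t-C\theta E^2(1+\ell)(B_i+B_i')\ge2\theta\xi t-\tfrac14h_i^2 .
\]
Now $kL^2=E^{-7/20}$ and $|dv|^2\le E|d\phi|^2$. So the left side of (\ref{cl}) is at least $(2\theta-\frac12)\Lambda+\theta^2/16k$. This exceeds the right side, because $y\le n$ and $k$ is small.
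\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Lemmas \ref{l4} and \ref{l3} give a configuration with $E=E_*(n)$ and $\mV\le C_n\Vol(g_0)$. Apply Lemma \ref{l5} repeatedly, with $c_k=\frac12k^{-2/3}$ at step $k$. Then $\log E_k$ grows like $k^{1/3}$, and $\sum(c_k^2+c_k/E_k)\le C_n$.

The metrics increase, so the radius is $O(k)$. By (\ref{col}) a $10\rho$-separated coloring has $\log q=O(k)$, and $\log(1+\ell)=O(k\log k)$. These implied constants may depend on $M$ and $g_0$. For large $k$, the hypotheses of Lemma \ref{l6} therefore hold and $\sum_{j\ge k}E_j^{-1/5}<1/20$. Let $F$ be the root map at such a step. Continue from $\bar F$ using Lemma \ref{l6}, with the same sequence $c_k$.
\end{proof}

\section{Extremal sequences}\label{s4}

From now on $F$, $\rho$, $q$ and the coloring are fixed. Call a sequence of configurations \emph{admissible} if it satisfies (\ref{adm}). Let $\upsilon$ be the infimum of $\liminf\mV$ over all admissible sequences. Thus $\upsilon\le C_n\Vol(g_0)$. By a diagonal argument there are \emph{extremal} sequences, that is, admissible sequences with $\mV\to\upsilon$.

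We omit the index $j$. Limits and $o(1)$ refer to $j\to\infty$. Section \ref{s4.1} produces Lipschitz maps along an extremal sequence, and Section \ref{s4.2} constructs the neck.

\subsection{A Lipschitz map}\label{s4.1}

\begin{prop}\label{p2}
There are an extremal sequence and smooth maps $\phi^\sharp:\mM\to\R^q$ such that
\[
\sup|\phi^\sharp-\phi|\to0,\qquad E|d\phi^\sharp|^2\le C_nq,\qquad\mu\{E|d\phi^\sharp|^2>n+1\}\to0 .
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{l6} with a fixed $c$ to an extremal sequence. The result is admissible, so the integral in that lemma has $\limsup$ at most $Cc\,\upsilon$. Letting $c\to0$ slowly, we obtain an extremal sequence for which $\psi=\sqrt E\,\phi$ satisfies
\begin{equation}\label{inm}
\int(|d\psi|^2-n)_+^2\,d\mu\to0 .
\end{equation}
Put $A=4(n+1)$ and $\mathcal B=\{|d\psi|>A/4\}$. Then $\int_{\mathcal B}(1+|d\psi|^2)d\mu\to0$. Let $\sigma\to0$ so slowly that this remains true after multiplication by $e^{2q/\sigma}$. Choose even integers $p$ with $p\sigma\to\infty$, and use
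\[
W^2=\sigma t^2+\bigl(1+(t/A)^p\bigr)^{2/p}.
\]
Then $t/W\le A$ and $W\le(1+o(1))\max(1,t/A)$.

For $i=1,\dots,q$ in turn, solve $\dv X=D\tan((w_i-\psi_i)/D)$ with $D=E^{1/3}$, and deform the metric and weight as in Lemma \ref{l1}. The measure $\mu$ does not change. In the final metric $g'$ we have $|dw_i|\le A$. Put $\phi^\sharp=w/\sqrt E$. The first two assertions are then clear.

Since $2|d\psi|\le D^2$, each step satisfies
\[
h^2+2\xi\dot h\ge2\xi t-2\xi|d\psi|_g\ge\log W-\sigma|d\psi|_g^2-\sigma^{-1}1_{\mathcal B}-o(1).
\]
Here we used $t\ge AW/2$ when $t\ge A$, and $W=1+o(1)$ when $t\le A$. Put $E''=(1-q\sigma)E$. By Lemma \ref{l3}, every map $\tilde\psi$ satisfies
\begin{equation}\label{test}
\mV\bigl(g',\tilde\psi/\sqrt E,E''\bigr)\le(1+o(1))\int\exp\Bigl((1-q\sigma)\bigl(|d\tilde\psi|_{g'}^2-|d\psi|_g^2\bigr)+\tfrac q\sigma1_{\mathcal B}\Bigr)d\mu .
\end{equation}
Taking $\tilde\psi=\psi$, we see that $(g',\phi,E'')$ is extremal. By the remark after Lemma \ref{l3}, its measure differs from $\mu$ by $o(1)$ in total variation. This will be our sequence. By (\ref{inm}), it remains to show that $|dw-d\psi|_{g'}\to0$ in $\mu$-measure.

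Let $\mathcal L(t)=\int_0^t\xi$. Multiplying the equation by $w_i-\psi_i$ and using convexity gives $\int\mathcal L(|\nabla w_i|)d\mu\le\int\mathcal L(|\nabla\psi_i|)d\mu$, in the metric of that step. Moreover
\[
(1-o(1))\tfrac{\sqrt\sigma}2\min(t,A)^2\le\mathcal L(t)\le(1+o(1))\tfrac{\sqrt\sigma}2t^2+(t-A/2)_+ .
\]
Hence $\int|dw|_{g'}^2d\mu\le\int|d\psi|_g^2d\mu+o(1)$.

Now take $\tilde\psi=(1-\tau)\psi+\tau w$ in (\ref{test}), with $\tau\in(0,1)$ fixed. This gives an admissible sequence, and
\[
|d\tilde\psi|_{g'}^2-|d\psi|_g^2\le\tau\bigl(|dw|_{g'}^2-|d\psi|_g^2\bigr)-\tau(1-\tau)|dw-d\psi|_{g'}^2 .
\]
The right side is bounded above everywhere and is $O(\tau)$ outside $\mathcal B$. Expanding the exponential, the definition of $\upsilon$ gives
\[
\limsup\int_{\mM\setminus\mathcal B}|dw-d\psi|_{g'}^2\,d\mu=O(\tau).
\]
Let $\tau\to0$.
\end{proof}

\subsection{The neck}\label{s4.2}

\begin{prop}\label{p3}
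Let $(g,\phi,E)$ be extremal, with optimal weights $f$. Then there are metrics $g'\ge g/2$, smooth functions $f'$, and functions $s:\mM\to[0,1]$ that are smooth on an open set $\mathcal W=\{s>0\}$ with null boundary, such that:
\begin{enumerate}
\item[(i)] $s$ is continuous, and $|f|\le C_n$ outside $\mathcal W$;
\item[(ii)] on $\mathcal W$, in the metric $g'$, we have $|\nabla s|\le C_n$ and $s^2R_{f'}-2s|\nabla s||\nabla f'|\ge f-C_n$;
\item[(iii)] $E^{-n/2}\int_{\mathcal W}e^{-f}dv_{g'}\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the weight tends to zero.} Put $f_0=1000n$ and
\[
\varphi=-\frac{40}{f_0}\arctan\frac f{f_0},\qquad\tilde g=e^{2\varphi}g,\qquad\tilde f=f+(n-1)\varphi,\qquad G=\frac{40\,|df|_{\tilde g}^2}{f_0^2+f^2}.
\]
By (\ref{conf}), the admissible configuration $(\tilde g,\phi,E)$ satisfies
\begin{equation}\label{slack}
P_{\tilde f}\ge e^{-2\varphi}(f-n/2)+n/2+G .
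\end{equation}
Apply Lemma \ref{l3} to it. The measure $\mathfrak m$ there is
\[
\exp\bigl(n\varphi+(1-e^{-2\varphi})(f-n/2)\bigr)\mu\le e^{-|\varphi f|/2}\mu .
\]
By extremality, $f\to0$ and $\zeta\to1$ in $\mu$-measure, and $\int(|\nabla\zeta|^2+\zeta^2G)d\mu\to0$. Let $\beta$ be a cutoff equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Then $\chi=1-\min(\zeta,1)\beta(f)$ equals $1$ on $\{|f|\ge1\}$, and
\begin{equation}\label{cap}
\int(\chi+|\nabla\chi|)\,d\mu\to0 .
\end{equation}

\emph{Step 2: a graph.} We now work with $(\tilde g,\tilde f)$, whose measure is uniformly comparable to that of $(g,f)$. By (\ref{slack}), $R_{\tilde f}\ge f-C+G$. Choose three smooth functions of one variable:
\begin{itemize}
\item $b\ge0$, vanishing on $[-f_0,f_0]$, with $f^2/f_0^2-2\le b(f)\le f^2/f_0^2$ and $|b'(f)|\le2|f|/f_0^2$;
\item $\alpha$ on $(-2,3)$, with $\alpha'>0$, $\alpha(-1)=0$ and $\alpha\to\pm\infty$ at the two ends;
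\item $\eta$, nonincreasing, with $\eta(w)=1/w$ on $[s_0,1]$, $\eta\le2/s_0$, and $\eta=0$ on $[2,\infty)$.
\end{itemize}
The small number $s_0>0$ may depend on $j$. Solve the graph equation
\[
\dv_{\tilde f}X=h=\alpha(w)-b(f)\eta(w),
\]
and put $g'=\tilde g+dw^2$ and $f'=\tilde f+\log W$.

Compare $w$ with $s_0+\underline w$, where $\underline w\le0$ is a smooth function of $f$ that equals $0$ for $|f|\ge3f_0$ and $-3$ for $|f|\le2f_0$. At a nonnegative maximum of $s_0+\underline w-w$ we would have $h\le\alpha(1)-2/s_0$, which the comparison principle excludes for small $s_0$. Hence
\begin{equation}\label{pos}
w>s_0\quad\text{on }\{|f|\ge3f_0\}.
\end{equation}
By convexity, $w$ minimizes $\int\bigl(W-1+\int_{-1}^w\alpha+b\int_w^2\eta\bigr)e^{-\tilde f}dv_{\tilde g}$. Comparing with $3\chi-1$ and using (\ref{cap}), we get
\begin{equation}\label{small}
\int_{\{w>0\}}W\,d\mu\to0 .
\end{equation}

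\emph{Step 3: the curvature.} We have $2\eta|b'||\nabla f|\le\frac12\eta^2(b+2)^2+\frac25G$ and $h^2\ge\frac34b^2\eta^2-C$. Lemma \ref{l1} and (\ref{gr}) give
\begin{equation}\label{neck}
R_{f'}(g')\ge f-C(1+\eta^2)+\tfrac18b^2\eta^2+\tfrac12G+|d\log W|_{g'}^2 .
\end{equation}
Choose $t_0\in(0,s_0/2)$ so that $\{w=t_0\}$ is null. Put $s=\varsigma(w-t_0)$, where $\varsigma$ is a fixed function that vanishes on $(-\infty,0]$, is smooth on $[0,\infty)$, equals $1$ on $[\frac12,\infty)$, and satisfies $t\le\varsigma(t)\le\min(1,Ct)$ on $[0,1]$. Then (\ref{pos}) gives (i), and (\ref{small}) gives (iii). Also $|\nabla s|\le C$, because $|dw|_{g'}\le1$.

Where $w\ge1$, the function $s$ is constant and (ii) follows from (\ref{neck}). Where $t_0<w<1$, we have $s\eta\le C$ and
\[
2s|\nabla s||\nabla f'|\le s^2\bigl(\tfrac12G+|d\log W|_{g'}^2\bigr)+C(1+f^2).
\]
If $|f|\le3f_0$, this proves (ii). If $|f|\ge3f_0$, then $s\eta\ge\frac12$ by (\ref{pos}). So $s^2$ times (\ref{neck}) contains the term $b^2/32$, which grows like $f^4$ and absorbs the errors.
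\end{proof}

\section{Construction of the cycle}\label{s5}

In this section we deduce Theorem \ref{t2} from the following estimate.

\begin{thm}\label{t4}
Let $S$ be an oriented Riemannian $m$-manifold without boundary, not necessarily complete, and let $f\in C^\infty(S)$. If $\Phi:S\to(-1,1)^m$ is proper and locally Lipschitz with $|d\Phi|\le L$, then
\[
|\deg\Phi|\le C(m,L)\int_Se^{-R_f}dv .
\]
\end{thm}

It suffices to prove $|M|^\Omega\le C_n\Vol(g_0)$, with locally constant coefficients, when $R_{g_0}\ge-1$. Indeed, if the Yamabe constant of $g$ is negative, then $g$ is conformal to a metric with $R=-1$. By H\"older's inequality its volume is at most $\int(R_g^-)^{n/2}$. Otherwise $M$ has metrics with $R\ge0$ and arbitrarily small volume.

Take the sequence of Proposition \ref{p2} and the sets $\mathcal W$ of Proposition \ref{p3}. Constants $C'$ may depend on $M,g_0,F,q$, but not on $j$. Section \ref{s5.1} defines integral chains, Section \ref{s5.2} shows that $\mathcal W$ contributes nothing to them homologically, and Section \ref{s5.3} concludes.

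\subsection{Integral chains}\label{s5.1}

For large $j$ we have $|\phi^\sharp-\bar F|\le1/10$. On each leaf let $\mathcal S_\gamma=\bar F(B(\gamma,\rho))\subset\R^q$. Let $\chi$ be a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. If $\gamma$ has color $i$, put
\[
F_\gamma^\sharp=\chi\bigl(\mathrm{dist}(\phi^\sharp,\mathcal S_\gamma)\bigr)\phi_i^\sharp\quad\text{on }B(\gamma,4\rho),
\]
and $F^\sharp_\gamma=0$ elsewhere. If $3\rho<d(x,\gamma)\le4\rho$, then $\bar F(x)$ is orthogonal to $\mathcal S_\gamma$, because the coloring is $10\rho$-separated. So $F^\sharp_\gamma$ is Lipschitz and supported in $B(\gamma,3\rho)$.

At each point at most one label of each color is \emph{active}, meaning $F_\gamma^\sharp\ne0$. Also $|F^\sharp|\ge9/10$ and $|dF^\sharp|\le C|d\phi^\sharp|$. Hence the probability vector $p_\gamma=(F_\gamma^\sharp)^2/|F^\sharp|^2$ satisfies
\begin{equation}\label{l1b}
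\sum_\gamma|dp_\gamma|\le C|d\phi^\sharp| .
\end{equation}
On each leaf, $p$ maps $\widetilde M$ to the complex $K$ whose simplices are the sets of labels of diameter at most $6\rho$.

As $M$ is aspherical, $\Gamma$ is torsion free and acts freely and cocompactly on $K$. Triangulate $M$, and let $[\mathcal T]$ be the fundamental chain of the lifted triangulation. Since $\widetilde M$ is contractible, there is an equivariant cellular map $\pi:K\to\widetilde M$. Consider the \emph{test cocycles} on $K$:
\[
\delta\tau^*\ \ (\tau\text{ an }(n-1)\text{-simplex of }K),\qquad\pi^*\tau^*\ \ (\tau\text{ an }n\text{-simplex of }\widetilde M).
\]
They have finite support and form finitely many $\Gamma$-orbits. For a test cocycle $c$, let $J_c$ be the set of labels within $6\rho$ of a vertex of its support.

Fix a second coloring, more than $6\rho$-separated, that is injective on every $J_c$. Attach independent exponential random variables of mean one to its colors. Let $e_\gamma$ be the variable attached to the color of $\gamma$, and let $e$ be the whole family.

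For a Borel set $V\subset\mM$ and an oriented $n$-simplex $\sigma$ of $K$, let $z_V(\sigma,\omega)$ be the signed number of points of $V$, on the leaf $\omega$, at which $p_\gamma/e_\gamma$ is maximal exactly for $\gamma\in\sigma$. This defines a chain $z_V$ with coefficients in $L^1(\Omega;\Z)$, whose norm we write as $|z_V|$.

\begin{lem}\label{l7}
We have $\mathbb E|z_V|\le n!\int_V\bigl(\sum_\gamma|dp_\gamma|\bigr)^ndv$. For almost every $e$, we have $\partial z_\mM=0$ and $\pi_*z_\mM=[\mathcal T]$.
\end{lem}

\begin{proof}
A point $x$ is counted for $\sigma$ when, for some $t>0$, we have $e_\gamma=tp_\gamma(x)$ for $\gamma\in\sigma$ and $e_\gamma>tp_\gamma(x)$ otherwise. Apply the area formula to $(x,t)\mapsto tp_\sigma(x)\in\R^{n+1}$. Since $\sum p_\gamma=1$, the expected number of such points is
\[
\int_V\int_0^\infty t^ne^{-t}\,|\det(p_\sigma,\partial_1p_\sigma,\dots,\partial_np_\sigma)|\,dt\,dv .
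\]
Almost surely they are all nondegenerate. Summing over $\sigma$ gives the inequality.

Almost surely, no point of a given leaf has $n+2$ maximal labels. Let $\lambda(x)$ be the $(n+2)$-nd largest of the ratios $p_\gamma/e_\gamma$. The normalization of $(p-\lambda e)_+$ is then a proper map from the leaf to the $n$-skeleton of $K$, and its degree over $\sigma$ is $z_\mM(\sigma)$. So $z_\mM$ is a cycle. The composition of this map with $\pi$ is at bounded distance from the identity of the uniformly contractible manifold $\widetilde M$, and so has degree one.
\end{proof}

Put $z=z_{\mM\setminus\mathcal W}$. By (\ref{l1b}), Proposition \ref{p3}(i) and Proposition \ref{p2},
\begin{equation}\label{few}
\mathbb E|z|\le C_n\int\bigl(E|d\phi^\sharp|^2\bigr)^{n/2}d\mu\le C_n\upsilon+o(1).
\end{equation}

\subsection{The region of small weight}\label{s5.2}

Fix $T>1$ such that the event $\mathcal E=\{T^{-1}\le e_\gamma\le T\text{ for all }\gamma\}$ has probability at least $3/4$.

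\begin{lem}\label{l8}
For every test cocycle $c$, we have $\mathbb E\bigl[1_{\mathcal E}\int_\Omega|\langle c,z_{\mathcal W}\rangle|\bigr]\to0$.
\end{lem}

\begin{proof}
Let $J=J_c$ and $m=\#J$. Define $\beta:\widetilde M\to\R^J$ on each leaf by $\beta_\gamma=\log\max(p_\gamma,1/(16qT^2))$. Then $|d\beta|_{g'}\le C'E^{-1/2}$. For $e\in\mathcal E$, the values of $\beta-\log e$ lie in a fixed cube.

For an $n$-simplex $\sigma$ with vertices in $J$, let $\sigma^*$ be the set of points $b$ in a larger cube such that $\max b\ge-\log(4qT)$ and the maximum is attained at every $\gamma\in\sigma$. With its natural orientation, $Y=\sum c(\sigma)\sigma^*$ is a polyhedral chain of dimension $m-n$.

Let $e\in\mathcal E$, and suppose that $\beta(x)-\log e$ is within $1/10$ of some $\sigma^*$ with $c(\sigma)\ne0$. Then the labels of $\sigma$ are active at $x$. So $x$ lies in a fixed ball, and all labels active at $x$ belong to $J$. The largest ratio is at least $1/qT$, and the nearly maximal labels are active and therefore span a simplex of $K$. As $\delta c=0$ on $K$, it follows that $\beta-\log e$ stays at distance at least $1/10$ from $\partial Y$. It also follows that $\langle c,z_{\mathcal W}\rangle$ is, up to sign, the intersection number of $(\beta-\log e)|_{\mathcal W}$ with $Y$.

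By Thom's theorem \cite{Th}, a positive multiple of $Y$ is represented by a Lipschitz map $\iota:(N,\partial N)\to(|Y|,|\partial Y|)$ from a compact oriented manifold of dimension $m-n$. Fix a metric $g_N$. On $\mathcal W\times\mathrm{int}\,N$, within one leaf, consider
\[
\hat g=s^{-2}(g'+Eg_N),\qquad\Phi(x,y)=\frac{\sqrt E}{s(x)}\bigl(\beta(x)-\iota(y)-\log e\bigr).
\]
For almost every $e$, the bracket has no zero on the null set $\partial\mathcal W\times N$. For large $j$, the map $\Phi$ is then proper over $(-1,1)^m$. Its degree is a nonzero integer multiple of $\langle c,z_{\mathcal W}\rangle$, and $|d\Phi|_{\hat g}\le C'$ over this cube.

By (\ref{conf}) and Proposition \ref{p3}(ii), the weight $f'-(m-1)\log s$ gives $\hat g$ weighted scalar curvature at least $f-C'$. Theorem \ref{t4} yields
\[
|\langle c,z_{\mathcal W}\rangle|\le C'E^{(m-n)/2}\int_{\Phi^{-1}((-1,1)^m)}s^{-m}e^{-f}\,dv_{g'}\,dv_{g_N}.
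\]
The variables $\log e_\gamma$, $\gamma\in J$, have a bounded joint density. So a given point $(x,y)$ belongs to the domain of integration with probability at most $C'(s/\sqrt E)^m$. Since $x$ stays in a fixed ball, the quantity in the lemma is at most $C'E^{-n/2}\int_{\mathcal W}e^{-f}dv_{g'}$. This tends to zero by Proposition \ref{p3}(iii).
\end{proof}

\subsection{Proof of Theorem \ref{t2}}\label{s5.3}

By Lemma \ref{l7}, $\partial z=-\partial z_{\mathcal W}$ and $[\mathcal T]-\pi_*z=\pi_*z_{\mathcal W}$. The coefficients of these two chains are the pairings of $z_{\mathcal W}$ with the test cocycles. By (\ref{few}), Lemma \ref{l8} and Markov's inequality, we can choose $e$ for each $j$ so that
\[
|z|\le C_n\upsilon+o(1),\qquad|\partial z|+\bigl|[\mathcal T]-\pi_*z\bigr|\to0 .
\]
After an approximation in $L^1$, we may assume that $z$ has locally constant coefficients.

Let $\mathsf s$ send a simplex of $K$ to the image under $\pi$ of its barycentric subdivision, regarded as a singular chain in $\widetilde M$. Let $\mathsf i$ be the corresponding inclusion of the simplicial chains of $\widetilde M$. Since $\widetilde M$ is contractible, $\mathsf s-\mathsf i\pi_*=\partial H+H\partial$ for an equivariant chain homotopy $H$. Then
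\[
z'=\mathsf sz-H\partial z+\mathsf i\bigl([\mathcal T]-\pi_*z\bigr)=\mathsf i[\mathcal T]+\partial Hz
\]
is a fundamental cycle with locally constant integer coefficients. The maps $H$ and $\mathsf i$ are bounded independently of $j$, because there are finitely many orbits of simplices. Therefore
\[
|z'|\le(n+1)!\,|z|+o(1)\le C_n\Vol(g_0)+o(1).
\]
This proves Theorem \ref{t2}, granted Theorem \ref{t4}.

\section{Proof of Theorem \ref{t4}}\label{s6}

We use Schoen--Yau descent \cite{SY1} with Gromov's $\mu$-bubbles, and choose a new optimal weight in each dimension. A related degree estimate appears in \cite{OA2}. The superharmonic function near the singular set follows \cite{BHHSZ,BW}. As in \cite{Bi}, that set is avoided by letting the prescribed mean curvature blow up. Section \ref{s6.1} sets up the induction, Section \ref{s6.2} treats the singular set, and Section \ref{s6.3} carries out the inductive step.

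\subsection{Slices}\label{s6.1}

We consider local minimizers $\mathcal U$ of
\begin{equation}\label{bub}
\int_{\partial\mathcal U}u-\int_{\mathcal U}hu,\qquad u>0\text{ and }h\text{ smooth},
\end{equation}
in an oriented Riemannian $(m+1)$-manifold. The boundary of a minimizer is the union of a smooth hypersurface $S$ and a closed set $\Sigma$ of Hausdorff dimension at most $m-7$ \cite{Ma}. Near $\Sigma$, the hypersurface $S$ has locally finite volume and locally bounded mean curvature. By (\ref{fol}) and (\ref{ibp}), its stability inequality implies
\begin{equation}\label{stab}
\int_S\bigl(4|\nabla v|^2+R_Sv^2\bigr)\ge\int_S\varrho v^2+2\int_S|\nabla(v/\sqrt u)|^2u,\qquad v\in C_c^\infty(S),
\end{equation}
whenever $\varrho\le R_{-\log u}+h^2-2|\nabla h|$.

An \emph{$m$-slice of size $r\le1$} is such a pair $(S,\Sigma)$, together with smooth ambient functions $\Phi$, $\lambda>0$ and $\varrho$. We require that $\Phi:S\cup\Sigma\to(-r,r)^m$ be proper, that $|d\Phi|\le\lambda$, and that (\ref{stab}) hold. We also allow $\Sigma=\emptyset$ and $S$ an arbitrary oriented manifold, with the last term of (\ref{stab}) omitted. Since $S$ has no boundary as a current, $\Phi$ has a degree. We shall prove that
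\begin{equation}\label{ind}
|\deg\Phi|\le C\int_Se^{C\Theta-\varrho},\qquad\Theta=\lambda^2+|\nabla\log\lambda|^2,\quad C=C(m,r).
\end{equation}
After smoothing $\Phi$ and shrinking the cube, Theorem \ref{t4} is the case of constant $\lambda$ and $\varrho=R_f$. For $m=0$ we have $\varrho\le0$, and (\ref{ind}) is clear.

\subsection{The singular set}\label{s6.2}

Let $\Sigma_0$ be the part of $\Sigma$ over $[-\frac78r,\frac78r]^m$, and let $S_0$ be the part of $S$ over $(-\frac34r,\frac34r)^m$.

\begin{lem}\label{l9}
For every neighborhood $\mathcal N$ of $\Sigma_0$ there are functions on $S_0$, namely a smooth $J\ge0$, a locally Lipschitz $\chi$ with values in $[0,1]$, and a continuous $k$ with values in $[-\infty,\infty]$, such that:
\begin{enumerate}
\item[(i)] $\int(4|\nabla v|^2+R_Sv^2)\ge\int(\varrho-1+4J)v^2$ for $v\in C_c^\infty(S_0)$;
\item[(ii)] $k=-\infty$ outside $\mathcal N$ and $k=+\infty$ near $\Sigma_0$; where finite, $k$ is locally Lipschitz and $2|\nabla k|\le k^2+2+3J$;
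\item[(iii)] $\chi=0$ on $\{k<0\}$, $\chi=1$ on $\{k>0\}$, and $|\nabla\chi|^2\le J$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\Sigma_0=\emptyset$, take $J=\chi=0$ and $k=-\infty$. Otherwise $m\ge7$. Let $d$ be the ambient distance to $\Sigma_0$, and choose $a>0$ small with $\{d\le3a\}\subset\mathcal N$. Choose $G_1$ with $\sqrt{G_1/2}\ge1+1/a$, and put $G_2=e^3G_1$.

Cover $\Sigma_0$ by finitely many ambient balls $B(p_i,a_i)$, with $p_i\in\Sigma_0$ and $\sum a_i^{m-6}$ as small as we please. Let $d_i$ be the distance to $p_i$, and let $\Delta_u$ be the Laplacian of $S$ with weight $u$. Since $\Delta_ud_i^2\ge2m-Cd_i$, the function $(d_i^2+a_i^2)^{-(m-3)/2}$ is $\Delta_u$-superharmonic within a fixed distance of $p_i$. Cut it off at that distance, call the result $\Gamma_i$, and put
\[
G=1+\sum a_i^{m-6}\Gamma_i,\qquad J=\tfrac18|\nabla\log G|^2 .
\]
For a fine enough cover we have $\Delta_uG\le1$ on $S_0$ and $G\le2$ on $\{d\ge a\}$. Moreover $G\ge a_i^{-3}/C$ on $B(p_i,2a_i)$, so we may assume that $\sqrt{G/G_2}\ge1+2/a_i$ there.

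The Hardy inequality associated with $\sqrt G$ is
\[
2\int|\nabla\zeta|^2u\ge\int\bigl(\tfrac12|\nabla\log G|^2-\Delta_uG/G\bigr)\zeta^2u .
\]
Together with (\ref{stab}) it gives (i). The function
\[
k_0=\bigl(\sqrt{G/G_2}-1\bigr)_+-\bigl(\sqrt{G_1/G}-1\bigr)_+
\]
satisfies $2|\nabla k_0|\le(|k_0|+1)|\nabla\log G|\le k_0^2+2+3J$. On each $B(p_i,2a_i)$ take its maximum with $2/(d_i-a_i)_+$. On $\{d\ge a\}$ take its minimum with $-2/(3a-d)_+$. Both of these functions satisfy $2|\nabla k|\le k^2$, and the result $k$ is continuous. This gives (ii). For (iii), let $\chi$ be affine in $\log G$ between $G_1$ and $G_2$.
\end{proof}

\subsection{The inductive step}\label{s6.3}

Write $\Phi=(\Phi_1,\Phi')$ and $r_1=r/8$. Let $C_1=C(m-1,2r_1)$ be the constant in (\ref{ind}) for the lower dimension.

\emph{The new map.} If $\Sigma_0\ne\emptyset$, then $\Phi'(\Sigma_0)$ is a compact null set. Choose $y_0\in(-r_1,r_1)^{m-1}$ outside it. Put
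\[
\hat\Phi=y_0+A(\Phi_1)(\Phi'-y_0),\qquad\hat\lambda=A_1(\Phi_1)\lambda .
\]
Here $A,A_1\ge1$ are smooth and equal to $1$ for $\Phi_1\ge-3r_1$. We choose $A$ so large for $\Phi_1\le-4r_1$ that $\hat\Phi$ lies outside $[-2r_1,2r_1]^{m-1}$ near that part of $\Sigma_0$. We choose $A_1$ so that $|d\hat\Phi|\le\hat\lambda$; for this, $A$ should start to increase only after $A_1$ has become large.

Now take small neighborhoods $\mathcal N\Subset\mathcal N'$ of $\Sigma_0$, and a cutoff $\chi_1$ equal to $1$ on $\mathcal N'$ and supported in a slightly larger neighborhood. Let $C_0$ be a bound for $C_1(\hat\lambda^2+|\nabla\log\hat\lambda|^2)$ near $\Sigma_0$, independent of these neighborhoods. If $\Sigma_0=\emptyset$, put $\hat\Phi=\Phi'$, $\hat\lambda=\lambda$, $y_0=0$ and $\chi_1=0$. Apply Lemma \ref{l9} to $\mathcal N$.

\emph{The prescribed curvature.} Let $\eta$ be odd and nondecreasing, equal to $0$ on $[-r_1,r_1]$ and to $+\infty$ on $[2r_1,\infty)$, with $2\eta'\le\frac12\eta^2+C(r)$. A tangent profile has these properties. Then $h_\infty=\max(\lambda\eta(\Phi_1),k)$ satisfies
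\[
2|\nabla h_\infty|\le h_\infty^2+Q-1,\qquad Q=C\Theta+3+3J .
\]

\emph{The weight.} Choose compact smooth domains $O'\Subset O\subset S_0$ such that $O'$ contains a neighborhood of the part of $S$ over $[-5r_1,5r_1]^m$, apart from a neighborhood of $\Sigma_0$ lying well inside $\{k=+\infty\}$. Put $V=C_1\Theta+Q+C_0\chi_1$. Minimize
\[
\int_O\bigl(4|\nabla v|^2+(R_S-V)v^2+v^2\log v^2-v^2\bigr)
\]
over $v\in H_0^1(O)$. A nonnegative minimizer is smooth and positive in the interior. The weight $u=v^2=e^{-f}$ satisfies $R_f=V+f$.

By Lemma \ref{l9}(i), $\int(V+f-\varrho+1-4J)u\ge0$. Using $1+x\le e^x$, we obtain
\begin{equation}\label{gibbs}
\int_O(1+\lambda^2+J)u\le\int_Oe^{\lambda^2+J+V-\varrho+1-4J}\le\int_{S_0}e^{C\Theta+4+C_0\chi_1-\varrho}.
\end{equation}

\emph{The bubble.} Truncate $h_\infty$ at $\pm K$ and mollify it. This gives a smooth $h$ with $2|\nabla h|\le h^2+Q$. Let $\mathcal U\subset O'$ minimize (\ref{bub}), with perimeter taken in the interior of $O'$.

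For large $K$, the set $\mathcal U$ contains any prescribed compact subset of the interior of $\{h_\infty=+\infty\}\cap O'$. To see this, let $w(t)$ be the weighted volume of $B_t\setminus\mathcal U$, for a small ball in that region. Comparison with $\mathcal U\cup B_t$ bounds the perimeter of $\mathcal U$ in $B_t$ by $w'-Kw$. So $w$ is exponentially small in $K$ on a smaller ball. The isoperimetric inequality gives $w^{(m-1)/m}\le Cw'$, so $w$ vanishes on a still smaller ball. In the same way, $\mathcal U$ misses any prescribed compact subset of the interior of $\{h_\infty=-\infty\}\cap O'$.

Hence, over $[-5r_1,5r_1]^m$, the boundary $\partial\mathcal U$ stays away from $\Sigma_0$ and lies in $\{\Phi_1<3r_1\}$. Its part in $\{\Phi_1\le-3r_1\}$ lies in $\mathcal N'$.

Let $S'\cup\Sigma'$ be the part of this boundary on which $\hat\Phi\in(-2r_1,2r_1)^{m-1}$. It lies in $\{\Phi_1>-4r_1\}$, so $\hat\Phi$ is proper on it. With $\hat\lambda$ and $\varrho'=R_f-Q$, it is an $(m-1)$-slice of size $2r_1$.

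Over points $\Phi'$ close to $y_0$ we are outside $\mathcal N'$, and $\mathcal U$ separates the two ends of the interval of $\Phi_1$. Let $\alpha$ be a form of top degree on $\R^{m-1}$ supported near $y_0$, and let $\beta$ be a smooth step function rising from $0$ to $1$ on $[-r_1,r_1]$. Stokes' theorem for $(1_{\mathcal U}-\beta(\Phi_1))\Phi'^*\alpha$ gives $\deg\hat\Phi|_{S'}=\pm\deg\Phi$. By the inductive hypothesis and the choice of $V$,
\begin{equation}\label{step}
|\deg\Phi|\le C_1\int_{S'}e^{V-Q-\varrho'}=C_1\int_{S'}u .
\end{equation}

\emph{The competitor.} Put $\Psi=\max(\Phi_1,(2\chi-1)r_1)$. Then $|\nabla\Psi|^2\le\lambda^2+J$. For $|t|<r_1$, the set $\{\Psi>t\}$ contains $\{h_\infty>0\}$ and misses $\{h_\infty<0\}$. It therefore maximizes the bulk integral in (\ref{bub}), up to the error of mollification, which is as small as we please. So up to that error, its weighted perimeter is at least that of $\mathcal U$. By the coarea formula,
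\[
2r_1\int_{S'}u\le\int_Ou|\nabla\Psi|\le\int_O(1+\lambda^2+J)u ,
\]
again up to an arbitrarily small error.

Combine this with (\ref{gibbs}) and (\ref{step}). The volume of $S_0\cap\mathrm{supp}\,\chi_1$ tends to zero as the neighborhoods shrink to $\Sigma_0$, while $C_0$ stays fixed. In the limit we obtain (\ref{ind}). This proves Theorem \ref{t4}, and with it Theorems \ref{t2} and \ref{t1}.

\end{document}
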